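# Shock-free solutions of the local minimal-time mean field game and of Hughes' model in dimension $d\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global existence for the first-order minimal-time mean field game with local congestion, and for the unregularized Hughes model of pedestrian flow. The results hold in every smooth bounded domain of dimension $d\ge2$, for positive initial densities, with no smallness or symmetry assumption. Outside a closed null set the density is continuous and the Hamilton–Jacobi equation holds classically. Every admissible datum has a continuum of such solutions. Both results follow from an h-principle for a quasilinear wave equation to which the two models reduce.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a smooth bounded domain. A crowd of density $\rho$ leaves through $\partial\Omega$ with speed limit $v(\rho)$. Put $f=\rho v$ and $c=1/v$. We assume
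$$v\in C^\infty([0,1]),\qquad v(1)=0,\qquad v'<0,\quad f''<0,\quad c''>0\ \text{ on }(0,1).$$
The standard example is $v=1-\rho$. Let $\hat\rho$ be the maximum point of $f$. The density satisfies
$$\partial_t\rho+\operatorname{div}(\rho V)=0,\qquad V=-v(\rho)\frac{\nabla\varphi}{|\nabla\varphi|},\tag{C}$$
where $\varphi=0$ on $\partial\Omega$ and $\varphi$ solves one of
$$-\partial_t\varphi+v(\rho)|\nabla\varphi|=1,\tag{G}$$
$$v(\rho)|\nabla\varphi|=1.\tag{H}$$
System (C), (G) is the minimal-time mean field game, in which agents anticipate the evolution of the crowd. System (C), (H) is Hughes' model [14], in which they treat the crowd as frozen.

### Previous results

For the game, equilibria are known to exist when $v(\rho)$ is replaced by a nonlocal functional of the density. This is due to Mazanti–Santambrogio [20], Dweik–Mazanti [9], Sadeghi Arjmand–Mazanti [23] and Mazanti [19]. Ducasse–Mazanti–Santambrogio [8] treat local coupling with diffusion added to both equations. They describe the first-order local model as the one that one would ideally study, and note that no general results exist for it. The theories of local mean field games in [1, 11] use monotonicity conditions that fail here.

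For Hughes' model, existence is known in dimension one [3, 5, 6]; see the survey [2]. Radial solutions are studied in [12]. In dimension two there are well-posedness theorems for regularized systems [13, 22]. Global existence and uniqueness for the original two-dimensional model are still listed as open in [24].

### Results

Let $S\subset[0,\infty)\times\Omega$ be closed in $\mathbb R^{1+d}$, and put
$$\mathcal R=([0,\infty)\times\overline\Omega)\setminus\big(S\cup(\{0\}\times\partial\Omega)\big).$$
We call $(\rho,\varphi)$ a **shock-free solution off $S$** if:

- $\rho\in C(\mathcal R;(0,1))$, $\varphi\in C^1(\mathcal R)$, $\nabla\varphi\ne0$, and $\varphi=0$ on $\partial\Omega$;
- (G), respectively (H), holds at every point of $\mathcal R$;
- (C) holds in distributions in the interior of $\mathcal R$.

As in [20, 23], a **Lagrangian equilibrium** is a finite measure $\mathbf Q$ on paths with the following properties. Its initial marginal is $\rho_0\,dx$, and its time-$t$ marginal restricted to $\Omega$ is $\rho(t)\,dx$. Almost every path obeys $|\dot\gamma|\le v(\rho(t,\gamma))$ and stops on reaching $\partial\Omega$. It arrives in finite time, and no Lipschitz path with the same starting point and speed limit arrives earlier.

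**Theorem 1 (the game).** *There is a compact null set $\Sigma\subset\Omega$, depending only on $\Omega$, with the following property. Let $\rho_0\in C(\Omega)$ satisfy $\rho_0>0$ and $\sup\rho_0<1$. Then there is a smooth $\Phi>0$ on $\Omega\setminus\Sigma$ such that, for every $K\ge1$, the game has a Lagrangian equilibrium in which the agents starting at $x$ exit at time $K\Phi(x)$.*

*Its density and value function form a shock-free solution of (C), (G) off $[0,\infty)\times\Sigma$, and (C) holds in all of $(0,\infty)\times\Omega$. The equilibrium property holds whatever values $\rho$ is given on $\Sigma$. If $\overline\Omega$ is diffeomorphic to a closed ball, $\Sigma$ can be taken to be one point.*

**Theorem 2 (Hughes' model).** *Let $\rho_0\in C^\infty(\overline\Omega;(0,1))$. For every small $\varepsilon>0$ there are a Borel function $\rho:[0,\infty)\times\overline\Omega\to(0,1)$ and a function $\varphi\in C([0,\infty)\times\overline\Omega)$ such that:*

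*(a) $\rho\in C([0,\infty);L^1)$, $\rho(0)=\rho_0$, (C) holds in distributions in $(0,\infty)\times\Omega$, and $\int\rho(t)=e^{-\varepsilon t}\int\rho_0$.*

*(b) $(\rho,\varphi)$ is shock-free off a closed set $S$ whose time sections $S_t$ are null.*

*(c) For every $t$, $\varphi(t,\cdot)$ is a viscosity solution of (H) in $\Omega$. For $x\notin S_t$, $\varphi(t,x)$ is the least time needed to reach $\partial\Omega$ under the frozen speed limit $v(\rho(t,\cdot))$.*

*(d) $\rho<\hat\rho$ on $(0,\infty)\times\partial\Omega$. Hence the Bardos–le Roux–Nédélec exit condition, as stated in [2], holds.*

Both theorems rest on the following flexibility result. A **slow plan** on $\mathcal R$ consists of $\bar\rho,\bar v\in C(\mathcal R)$ and $\bar\varphi\in C^\infty(\mathcal R)$ such that $\nabla\bar\varphi\neq0$, $\bar\varphi>0$ in $\Omega$, $\bar\varphi=0$ on $\partial\Omega$, and
$$0<\bar\rho<1,\qquad 0<\bar v<v(\bar\rho),\qquad \partial_t\bar\rho=\operatorname{div}\Big(\bar\rho\,\bar v\,\frac{\nabla\bar\varphi}{|\nabla\bar\varphi|}\Big).$$
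In case (H) we also require $v(\bar\rho)|\nabla\bar\varphi|=1$. In case (G) we require $S=[0,\infty)\times\Sigma$ for a compact set $\Sigma$, and $-\partial_t\bar\varphi+\bar v|\nabla\bar\varphi|=1$. Thus everyone walks strictly below the speed limit.

**Theorem 3 (h-principle).** *For every slow plan and every continuous $\omega>0$ on $\mathcal R$, there is a shock-free solution off $S$ with $|\varphi-\bar\varphi|\le\omega$. It satisfies $(\rho,\varphi)=(\bar\rho,\bar\varphi)$ at $t=0$. On $(0,\infty)\times\partial\Omega$ it satisfies $f(\rho)=\bar\rho\bar v$ and $\rho<\hat\rho$.*

**Scope.** Varying $K$ or $\varepsilon$ gives a continuum of solutions. So no admissibility condition on shocks away from the singular set can restore uniqueness. We do not claim Kruzhkov inequalities, which involve the divergence of our merely continuous direction field. Nor do we claim that the solutions are vanishing-viscosity limits. Initial vacuum and walls are not treated. The density may approach $0$ or $1$ near the singular set, and in Theorem 1 the function $\Phi$ tends to infinity at $\Sigma$.

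**Method.** The iteration follows the pattern of Nash [21] and De Lellis–Székelyhidi [7]. Related constructions for hyperbolic systems use incompressible or linearly degenerate waves [10, 18]. Our equation is scalar, and its waves resonate with their own second harmonics. We spread each correction over many waves with cubic phase shifts, so that these resonances add up to a small Weyl sum. The use of arrival time as a coordinate is in the spirit of Nash flows over time on networks [15].

## 2. Reduction to a wave equation

A *gauge* is a positive continuous function. By a partition of unity, for any gauge there is a smooth gauge $\ell$ with $\ell+|D\ell|$ below it.

We write $y=(y_0,x)$, and use $D$ and $\operatorname{Div}$ for the gradient and divergence in $y$. Vectors are written $\xi=(\xi^0,\xi^x)$.

### 2.1. A common form

Let $I=(c(0),\infty)$, let $R:I\to(0,1)$ be the inverse function of $c$, and let $q(p)=f(R(p))=R(p)/p$. Then $R'>0>R''$.

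A *state* is $\zeta=(b,P)$ with $p=|P|\in I$, and with $b>0$ in case (G). Write $e=P/p$ and set
$$\text{(H): } A=R(p),\ \beta=1;\qquad\qquad \text{(G): } A=0,\ \beta=b.$$
Define
$$\mathcal J(\zeta,j)=(A,\beta j e),\qquad F(\zeta)=\mathcal J(\zeta,q(p)).$$
These fluxes lie in $\mathbb E=\mathbb R^{1+d}$ in case (H), and in $\mathbb E=\{0\}\times\mathbb R^d$ in case (G). Both models reduce to
$$\operatorname{Div}F(Du)=0,\qquad \rho=R(|\nabla u|).\tag{1}$$

In case (H), take $y_0=t$ and $u=-\varphi$.

In case (G), the arrival time $T=t+\varphi$ satisfies $\partial_tT=v(\rho)|\nabla T|>0$. Take $y_0=s=T(t,x)$, and let $t=u(s,x)$ be the inverse function. Then $\nabla u=-\nabla T/\partial_tT$, so (G) says $|\nabla u|=c(\rho)$. Moreover $V=\nabla u/|\nabla u|^2$ and $\partial_tT+V\cdot\nabla T=0$. For $C^1_c$ test functions related by $\phi(t,x)=\tilde\phi(T(t,x),x)$, it follows that
$$\iint\rho\,(\partial_t\phi+V\cdot\nabla\phi)\,dt\,dx=\iint \partial_su\;\rho V\cdot\nabla_x\tilde\phi\,ds\,dx .$$
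Hence (C), (G) is equivalent to (1) for $C^1$ functions.

Apply the same transformation to a slow plan. It maps $\mathcal R$ to a smooth manifold with boundary $X\subset\mathbb R^{1+d}$, with interior $X^\circ$. The boundary $\Gamma$ is the disjoint union of an initial part and an exit part. We obtain $\bar u\in C^\infty(X)$ with $D\bar u=\bar\zeta=(\bar b,\bar p\,\bar e)$. With $\bar\jmath=\bar\rho\bar v$,
$$\bar J=\mathcal J(\bar\zeta,\bar\jmath),\qquad \operatorname{Div}\bar J=0,\qquad 0<\bar\jmath<q(\bar p).$$
In case (G) the last inequality holds because $\bar p=1/\bar v>c(\bar\rho)$.

In Sections 2–4, $C$ denotes a locally bounded function on $X$, and $O(\cdot)$ refers to such a bound.

### 2.2. A family of slower fluxes

**Lemma 4.** *There is a smooth $g\ge0$ on $X\times I$, compactly supported in $p$ locally uniformly in $y$, with the following properties. The functions $q_\mu=q-\mu g$, $0\le\mu\le1$, are positive, and $q_1(y,\cdot)<\bar\jmath(y)/2$. In case (H), $(q_\mu\circ c)''<0$. In case (G), $(pq_\mu)'>0$.*

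*Proof.* The conditions are preserved by convex combinations. By a partition of unity it suffices to construct $q_1$ when $\bar\jmath$ is constant.

Choose a smooth concave $\Psi$ with $\Psi'>0$, $\Psi<\bar\jmath/2$, and $\Psi(a)=a$ near $0$. Then $f_1=\Psi\circ f$ satisfies $f_1''<0$ and $0<f_1\le f$ on $(0,1)$, and it equals $f$ near $0$ and $1$.

In case (H), take $q_1=f_1\circ R$. In case (G), the map $\rho\mapsto\rho/f_1(\rho)$ is an increasing diffeomorphism onto $I$. Let $R_1\le R$ be its inverse, and take $q_1=R_1/p=f_1\circ R_1$. ∎

Put $k_\mu=q_\mu/p$ and
$$F_\mu(y,\zeta)=\mathcal J(\zeta,q_\mu(y,p))=(A,BP),\qquad B=\beta k_\mu .$$

**Normalization of $b$.** In case (H), $F_\mu$ does not depend on $b$. In case (G), $F_\mu(y,b,P)=bF_\mu(y,1,P)$. A computation at $(1,P)$ is then transported to $(b,P)$ by multiplying all fluxes, and the $0$-th component of all frequencies, by $b$. This preserves orthogonality between fluxes and frequencies, because fluxes have no $0$-th component.

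We therefore write pointwise computations with $b=1$, and **no constant depends on $b$**. Accordingly, $\operatorname{dist}(\zeta,\zeta')$ means $|P-P'|+|b-b'|$ in case (H), and $|P-P'|+|\log(b/b')|$ in case (G).

### 2.3. Null frequencies and their mean flux

Fix $(y,\mu,\zeta)$ and drop the subscript $\mu$. Primes denote $p$-derivatives. Write $\xi^x=\xi^\parallel e+\xi^\perp$. The symbol of the linearized equation is the Lorentzian form
$$L(\xi)=\xi\cdot DF\,\xi=\kappa\,\xi^0\xi^\parallel+q'(\xi^\parallel)^2+k|\xi^\perp|^2,$$
where $\kappa=R'$ in case (H) and $\kappa=q$ in case (G). For $z\in e^\perp$ let
$$\xi(z)=\Big(-\frac{q'+k|z|^2}{\kappa},\ e+z\Big).$$
Then
$$L(\xi(z))=0,\qquad L\big(\xi(z)\pm\xi(z')\big)=\mp k|z-z'|^2.\tag{2}$$

Let $Q(z)=\frac12D^2F[\xi(z),\xi(z)]$. Expanding $q(|P|)P/|P|$ in the direction $e+z$ gives the first-order coefficient $q'e+kz$ and the second-order coefficient $\frac12(q''+k'|z|^2)e+k'z$. Hence $Q=(Q^0,\,Q^\parallel e+Q^\perp z)$, where
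$$\text{(H):}\quad Q^0=\tfrac12\Big(R''+\frac{R'}{p}|z|^2\Big),\qquad Q^\parallel=\tfrac12\big(q''+k'|z|^2\big),\qquad Q^\perp=k';$$
$$\text{(G):}\quad Q^0=0,\qquad Q^\parallel=\frac{q''}2-\frac{q'^2}{q}-\frac{(pq)'}{2p^2}|z|^2,\qquad Q^\perp=-\frac{q}{p^2}(1+|z|^2).$$

In case (H), $k'$ can vanish: for $v=1-\rho$ and $\mu=0$ it does so at $\rho=1/3$. This requires a separate device in Section 3. Define $\hat Q=(Q^0,Q^\parallel e+z)$ in case (H), and $\hat Q=Q$ in case (G). We identify $e^\perp$ with $\mathbb R^{d-1}$ by any isometry.

**Lemma 5.** *There is a finite symmetric set $Z\subset\mathbb R^{d-1}\setminus\{0\}$, spanning $\mathbb R^{d-1}$, such that the vectors $\hat Q(z)$, $z\in Z$, span $\mathbb E$, and $-(0,e)$ is a combination of them with strictly positive coefficients.*

*Proof.* Let $(e_i)$ be an orthonormal basis of $e^\perp$. In case (G), $Q^\perp\ne0$, and $Q^\parallel<0$ when $|z|=a$ is large. Take $Z=\{\pm ae_i\}$.

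In case (H), the point $(Q^0,Q^\parallel)$ moves along a line as $|z|^2$ increases, and $Q^0$ changes sign at $|z|^2=-pR''/R'>0$. Write $q=\tilde f\circ R$, where $\tilde f>0>\tilde f''$. At that value of $|z|$,
$$2Q^\parallel=\tilde f''R'^2+\frac{\tilde fR''}{pR'}<0 .$$
Take $Z=\{\pm a_1e_i,\pm a_2e_i\}$, with $a_1,a_2$ on either side of that value. ∎

## 3. The iteration

A *potential* is an antisymmetric matrix field $M$, with zero $0$-th row and column in case (G). Thus $\operatorname{Div}M$ is $\mathbb E$-valued and divergence free.

**Proposition 6.** *There are gauges $\eta_0,C_0$ on $X$ with the following property. Let $u_0\in C^1(X^\circ)$, $J_0\in C(X^\circ;\mathbb E)$ and $\mu_0\in C(X^\circ;(0,1])$. Suppose that $Du_0$ is everywhere a state, that $g_0=g(y,|\nabla u_0|)>0$, and that*
$$|J_0-F_{\mu_0}(y,Du_0)|\le\eta_0\,\beta\,(\mu_0g_0)^2.\tag{3}$$
*Then for every gauge $\omega$ on $X^\circ$ there are $u\in C^1(X^\circ)$, with $Du$ everywhere a state, and a continuous potential $M$ such that*
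$$F(Du)=J_0+\operatorname{Div}M,\qquad |u-u_0|+|M|\le\omega,\qquad \operatorname{dist}(Du,Du_0)\le C_0\sqrt{\mu_0}.$$

### Step 1. Packets

A *packet* is a finite arithmetic progression $z_1,\dots,z_N$ in $\mathbb R^{d-1}$. We write $\langle\cdot\rangle_{\mathcal P}$ for the average over a packet $\mathcal P$.

The parameter set $\Pi=\{(y,\mu,p):(y,p)\in\operatorname{supp}g,\ 0\le\mu\le1\}$ projects properly to $X$. The conclusion of Lemma 5 is stable under small perturbations. So we can cover $\Pi$ by a locally finite family of compact sets $\Pi_\iota$, each with a finite set $Z_\iota$ and a number $\eta_\iota>0$, such that the following holds.

Suppose the parameters lie in $\Pi_\iota$, and $\mathcal P_z\subset B(z,\eta_\iota)$ is a packet for each $z\in Z_\iota$. Then for every $E\in\mathbb E$ with $|E|\le\eta_\iota$ there are weights $w_z\in[\eta_\iota,1/\eta_\iota]$ with
$$\sum_z w_z\langle\hat Q\rangle_{\mathcal P_z}=-(0,e)+E.\tag{4}$$
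The vectors $e+z$, $z\in Z_\iota$, span $\mathbb R^d$. Taking $\eta_\iota$ small, we may therefore also require that every $E'\in e^\perp$ can be written as
$$E'=\sum_zw_z\epsilon_z\,(e+\bar z),\qquad|\epsilon_z|\le C_\iota|E'|,\tag{5}$$
where $\bar z$ is the mean of $\mathcal P_z$.

The projections $X_\iota$ of the $\Pi_\iota$ are locally finite in $X$. Fix a gauge $\eta\le1$ on $X$ with $\eta\le\eta_\iota$ on $X_\iota$.

Let $\gamma(z)=\xi(z)\cdot Q(z)$, and let $n_d$ be the number of colours in the Whitney covers of Step 3. For each $\iota$, each $z\in Z_\iota$ and each of the $n_d$ colours, choose a packet in $B(z,\eta_\iota)$ such that
$$\Big|\frac1N\sum_{l=1}^N\gamma(z_l)\cos\big(2l^3+\mathfrak p(l)\big)\Big|\le\frac{\eta_\iota}{100\,|Z_\iota|}\,\min_{X_\iota}\eta\tag{6}$$
for all parameters in $\Pi_\iota$ and all real polynomials $\mathfrak p$ of degree at most $2$.

This is possible. Since $1/\pi$ is irrational, Weyl's inequality [25, Lemma 2.4] gives an $N$ for which $N^{-1}\sum_l e^{i(2l^3+\mathfrak p(l))}$ is as small as we wish, uniformly in $\mathfrak p$. We then take the packet so narrow that $\gamma$ is nearly constant on it.

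Choosing the packets successively in generic position, we also arrange that **all points of all packets have different moduli**.

### Step 2. The inductive statement

Let $\delta\le1/2$ be a gauge on $X$, to be fixed in Step 6. The constants $C$ below may depend on the packets, but not on $\delta$ or on the stage of the iteration.

For a triple $(u,J,\mu)$ put
$$r=\delta\mu\,g(y,|\nabla u|),\qquad\mathcal E=\beta^{-1}\big(J-F_\mu(y,Du)\big).$$
Let $\mathcal E^\perp$ be the component of $\mathcal E$ in $\{0\}\times e^\perp$. Note that $r\le\delta\max f$. The inductive hypothesis is
$$r>0,\qquad|\mathcal E|\le\eta r,\qquad|\mathcal E^\perp|\le r^{7/4}.\tag{7}$$

We construct $u^+$ and $J^+=J+\operatorname{Div}M$ satisfying (7) with $\mu^+=(1-\delta)\mu$. The functions $u^+-u$ and $M$ will be smooth and smaller than any prescribed gauge on $X^\circ$, and
$$\operatorname{dist}(Du^+,Du)\le C\sqrt r.\tag{8}$$

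In Steps 3–6, the symbols $F,B,L,Q$ refer to $F_{\mu^+}$. With $\zeta=Du$ and $b=1$,
$$J-F(\zeta)=-r(0,e)+\mathcal E.$$

### Step 3. The waves

Take a smooth gauge $\ell$ on $X^\circ$ with $|D\ell|\le\frac1{10}$ and $\ell\le\frac1{10}\min(1,\operatorname{dist}(\cdot,\partial X^\circ))$. The Whitney construction gives a locally finite cover by balls $B(y_i,\ell(y_i))$, coloured with $n_d$ colours so that intersecting balls have different colours. It also gives smooth cutoffs $\chi_i$ supported in these balls, with $\sum\chi_i^2=1$ and $|D\chi_i|\le C_d/\ell(y_i)$. Put $\lambda_i=\ell(y_i)^{-2}$.

We write $o(1)$ for a quantity that can be made smaller than any prescribed gauge on $X^\circ$ by taking $\ell+|D\ell|$ below a suitable gauge. The oscillations of $Du,J,\mu,r,\eta$ on each ball are $o(1)$. So is $|D\chi_i|/\lambda_i$, and so is $\lambda_i/\lambda_{i'}-1$ for intersecting balls.

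For each ball, evaluate all data at its centre $y_i$. Pick $\iota$ with $(y_i,\mu^+,p)\in\Pi_\iota$, and use the packets belonging to $\iota$ and to the colour of the ball.

- In case (G), apply (4) with $E=\mathcal E/r$, and put $\epsilon_z=0$.
- In case (H), apply (4) with $E=(\mathcal E-\mathcal E^\perp)/r$. Then $\sum w_z\bar z=0$, so (4) also holds with $Q$ in place of $\hat Q$. Apply (5) with $E'=\mathcal E^\perp/r$.

By (7), $|\epsilon_z|\le Cr^{3/4}$.

A *wave* $\nu$ consists of a ball $i$ and a point $z_\nu=z_l$ of one of its packets $\mathcal P_z$. With $N$ the length of that packet, set
$$\epsilon_\nu=\epsilon_z,\qquad\alpha_\nu=\chi_i\sqrt{2r(y_i)w_z/N},\qquad \xi_\nu=\xi(z_\nu)-(\epsilon_\nu p/\kappa,\,0),$$
$$\theta_\nu=\lambda_i\,\xi_\nu\cdot y+l^3,\qquad Q_\nu=Q(z_\nu)+\epsilon_\nu(0,e+z_\nu).$$
The shift of $\xi^0_\nu$ occurs only in case (H). There it does not affect $DF\,\xi_\nu$ or $D^2F[\xi_\nu,\xi_\nu]$.

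Fix $y\in X^\circ$ and consider the waves whose balls contain $y$. Until the end of Step 4, all relations are understood at $y$ and up to $o(1)$. By construction,
$$L(\xi_\nu)=-\epsilon_\nu p,\qquad\sum_\nu\tfrac12\alpha_\nu^2Q_\nu=J-F(\zeta).\tag{9}$$

As $y$ ranges over a compact subset of $X$, only finitely many packets can occur, whatever the choice of $\ell$. Hence at most $C$ waves are present. Distinct waves satisfy $\big||z_\nu|-|z_{\nu'}|\big|\ge1/C$. By (2), for small $\delta$,
$$|L(\xi_\nu\pm\xi_{\nu'})|\ge1/C\qquad(\nu\ne\nu').\tag{10}$$

### Step 4. Correctors

A *mode of degree $n$* is an expression
$$\alpha_{\nu_1}\cdots\alpha_{\nu_n}W\cos\Theta,\qquad\Theta=\theta_{\nu_1}\pm\dots\pm\theta_{\nu_n},\qquad|W|\le C.$$
Its size is $O(r^{n/2})$, and its frequency is $\Xi=\xi_{\nu_1}\pm\dots\pm\xi_{\nu_n}$. Call it *solenoidal* if $W\in\mathbb E$, $W\cdot\Xi=0$ and $|\Xi^x|\ge1/C$.

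Put
$$U_1=\sum_\nu\alpha_\nu\xi_\nu\cos\theta_\nu,\qquad E_1=\sum_\nu\alpha_\nu\epsilon_\nu\cos\theta_\nu=O(r^{5/4}).$$
We shall choose a vector $U_2$ and scalars $E_2,E_3$, each a sum of modes of the indicated degree. Let
$$A_1=DA\,U_1,\qquad A_2=DA\,U_2+\tfrac12D^2A[U_1,U_1],$$
and define $B_1,B_2$ in the same way. The model for the new flux is
$$\hat J=\Big(A+A_1+A_2,\ (B+B_1+B_2+E_1+E_2+E_3)(P+U_1^x+U_2^x)\Big).\tag{11}$$
We expand (11) by degree. The term of degree $0$ is $F(\zeta)$.

*Degree 1.* This term is
$$DF\,U_1+(0,E_1P)=\sum_\nu\alpha_\nu\big(DF\,\xi_\nu+\epsilon_\nu(0,P)\big)\cos\theta_\nu.$$
Its modes are solenoidal by (9).

*Degree 2.* This term is the sum of $DF\,U_2+(0,E_2P)$ and
$$\tfrac12D^2F[U_1,U_1]+(0,E_1U_1^x)=\sum_\nu\tfrac12\alpha_\nu^2Q_\nu(1+\cos2\theta_\nu)+\sum_{\nu<\nu',\,\pm}\alpha_\nu\alpha_{\nu'}W_{\nu\nu'}\cos(\theta_\nu\pm\theta_{\nu'}),$$
where $W_{\nu\nu'}\in\mathbb E$ and $|W_{\nu\nu'}|\le C$. Writing $\Xi=\xi_\nu\pm\xi_{\nu'}$ and using (10), set
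$$U_2=-\sum_{\nu<\nu',\,\pm}\alpha_\nu\alpha_{\nu'}\frac{\Xi\cdot W_{\nu\nu'}}{L(\Xi)}\,\Xi\,\cos(\theta_\nu\pm\theta_{\nu'}),\qquad E_2=-\frac1{2p}\sum_\nu\alpha_\nu^2(\xi_\nu\cdot Q_\nu)\cos2\theta_\nu .$$
By (9), the term of degree $2$ is then $J-F(\zeta)$ plus solenoidal modes.

Within one packet of one ball, $\alpha_\nu$ and $\epsilon_\nu$ do not depend on $l$, and $\xi_\nu$ is a quadratic polynomial in $l$. So $2\theta_\nu=2l^3+\mathfrak p(l)$ with $\deg\mathfrak p\le2$. Also $\xi_\nu\cdot Q_\nu=\gamma(z_\nu)+O(r^{3/4})$. Thus (6) and $\sum\chi_i^2=1$ give the key estimate
$$p\,|E_2|\le\frac{\eta r}{100}+Cr^{7/4}.\tag{12}$$

*Degree 3.* This term is
$$\big(0,\ (B_1+E_1)U_2^x+(B_2+E_2)U_1^x\big)+(0,E_3P).$$
The first summand is a sum of modes of degree $3$. Each $\xi_\nu^\parallel$ equals $1$, so for each of these modes $\Xi^\parallel$ is an odd integer. If the mode has coefficient $W$, include in $E_3$ the same mode with coefficient $-\Xi\cdot W/(p\,\Xi^\parallel)$. Then all modes of degree $3$ are solenoidal, and $E_3=O(r^{3/2})$.

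The remaining terms are $O(r^2)$. Altogether,
$$\hat J=J+\mathcal W+O(r^2),\tag{13}$$
where $\mathcal W$ is a sum of solenoidal modes.

### Step 5. Exact gradients and divergences

In each mode, freeze $W$ at some point common to the balls involved. This changes the mode by $o(1)$. If $\lambda$ is one of the $\lambda_i$ involved, then $D\Theta=\lambda(\Xi+o(1))$. Write $\alpha=\alpha_{\nu_1}\cdots\alpha_{\nu_n}$.

A mode of $U_1+U_2$ has $W=a\,\Xi$ with $a$ scalar. It equals $D(\lambda^{-1}a\alpha\sin\Theta)+o(1)$. A solenoidal mode equals
$$\operatorname{Div}\Big(\frac{W\otimes \mathbf n-\mathbf n\otimes W}{\lambda|\mathbf n|^2}\,\alpha\sin\Theta\Big)+o(1),\qquad \mathbf n=(0,\Xi^x).$$
Summing these locally finite families gives $u^+$ and $J^+=J+\operatorname{Div}M$. Both $u^+-u$ and $M$ are smooth and $o(1)$. By (13),
$$Du^+=\zeta+U_1+U_2+o(1),\qquad J^+=\hat J+O(r^2)+o(1).$$
Since $r$ is a gauge on $X^\circ$, we can choose $\ell$ so that all the $o(1)$ errors are at most $r^2$. In particular (8) holds.

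### Step 6. Closing the induction

Let $P^+=\nabla u^+$. By Taylor's formula and (11),
$$J^+-F(Du^+)=\Big(O(r^{3/2}),\ \big(E_1+E_2+O(r^{3/2})\big)P^+\Big)+O(r^2).$$
For small $\delta$ we have $|P^+|\le2p$, and $\beta$ changes by at most a factor $2$. With (12), this gives
$$|\mathcal E^+|\le\frac{\eta r}{25}+Cr^{5/4},\qquad|(\mathcal E^+)^\perp|\le Cr^2,$$
where $\perp$ now refers to the direction of $P^+$.

The function $g(y,\cdot)$ is smooth, nonnegative and compactly supported, so $g'^2\le2g\sup|g''|$. Thus $\sqrt g$ is $C$-Lipschitz in $p$, and by (8) it changes by at most $C\sqrt{\delta g}$. For small $\delta$ we get $g(y,|P^+|)\ge g(y,p)/2$, and hence $r^+\ge r/4$.

Now fix the gauge $\delta$ so small that all the smallness conditions above hold, and that $r\le1$, $Cr^{1/4}\le\eta/5$ and $Cr^{1/4}\le4^{-7/4}$. This choice does not depend on the stage. Then $(u^+,J^+,\mu^+)$ satisfies (7).

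### Step 7. Convergence

Put $\eta_0=\eta\delta^2$, so that (3) implies (7). Iterate, making the sum of the $n$-th increments of $u$ and $M$ smaller than $2^{-n}\omega$. Since $\mu_n=(1-\delta)^n\mu_0$, estimate (8) gives
$$\sum_n\operatorname{dist}(Du_{n+1},Du_n)\le C\sqrt{\mu_0}\sum_n(1-\delta)^{n/2}\le C_0\sqrt{\mu_0},$$
and the series converges locally uniformly. So $u_n\to u$ in $C^1_{\rm loc}$.

The limit $Du$ is a state, because $(y,|\nabla u|)\in\operatorname{supp}g$ and, in case (G), $\log b_n$ converges. By (7), $J_n\to F_0(Du)$ locally uniformly, and $F_0$ is the original flux. This proves Proposition 6. ∎

## 4. Boundary layers and proof of Theorem 3

We modify the plan near $\Gamma$ so that $\mu_0\to0$ there.

For $y$ near $\Gamma$, define a path $(\zeta_\sigma,j_\sigma)$, $0\le\sigma\le1$, which equals $(\bar\zeta,\bar\jmath)$ at $\sigma=1$. Let $\rho_-<\hat\rho$ be the smaller root of $f=\bar\jmath$.

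| Part of $\Gamma$ | $p_\sigma$ | $\zeta_\sigma$ | $j_\sigma$ |
|---|---|---|---|
| initial, (H) | $\bar p$ | $\bar\zeta$ | $\sigma\bar\jmath+(1-\sigma)q(\bar p)$ |
| initial, (G) | $\sigma\bar p+(1-\sigma)c(\bar\rho)$ | $(p_\sigma/\bar p)\,\bar\zeta$ | $\bar\rho/p_\sigma$ |
| exit, both cases | $\sigma\bar p+(1-\sigma)c(\rho_-)$ | $(\bar b,\,p_\sigma\bar e)$ | $\bar\jmath$ |

In each row,
$$j_\sigma\ge\bar\jmath,\qquad\sigma/C\le q(p_\sigma)-j_\sigma\le C\sigma.\tag{14}$$
For the last row this uses the concavity of $f$ and $f(R(\bar p))>\bar\jmath$.

The difference $\zeta_\sigma-\bar\zeta$ is a continuous multiple of a smooth vector field normal to $\Gamma$. (In case (G) the initial part of $\Gamma$ is $\{\bar u=0\}$.) The difference $\mathcal J(\zeta_\sigma,j_\sigma)-\bar J$ vanishes in case (G). In case (H) it is a continuous multiple of a smooth field tangent to $\Gamma$.

Let $d_\Gamma$ be a smooth defining function of $\Gamma$, positive on $X^\circ$. Near $\Gamma$ we can therefore write
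$$\zeta_\sigma-\bar\zeta=a\,Dd_\Gamma+O(d_\Gamma),\qquad\mathcal J(\zeta_\sigma,j_\sigma)-\bar J=\Lambda\,Dd_\Gamma+O(d_\Gamma).$$
The scalar $a$ and the antisymmetric matrix $\Lambda$ are continuous in $(y,\sigma)$ and vanish at $\sigma=1$. In case (G), $\Lambda=0$. Cut them off outside an arbitrarily small neighbourhood of $\Gamma$.

Let $\omega_1$ be a small gauge on $X$. Changing $a$ and $\Lambda$ by at most $\omega_1\sigma^2$, we may assume that they are smooth on $X\times(0,1]$ and still vanish at $\sigma=1$. Choose a smooth gauge $\ell$ on $X\times(0,1]$ with
$$\big(1+|a|+|\Lambda|+|D_ya|+|D_y\Lambda|\big)\big(\ell+|D_y\ell|\big)\le\omega_1\sigma.$$
Define a continuous function $\sigma(y)\in[0,1]$, vanishing exactly on $\Gamma$, by
$$\int_0^{\sigma(y)}\ell(y,\tau)\,d\tau=\min\Big(d_\Gamma(y),\int_0^1\ell(y,\tau)\,d\tau\Big).$$
In the layer $\{\sigma<1\}$ we have $d_\Gamma\le\omega_1\sigma^2$. For small $\omega_1$ the layer lies where the cutoff equals one. Outside the layer, $(\zeta_\sigma,j_\sigma)$ means $(\bar\zeta,\bar\jmath)$.

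Put
$$u_0=\bar u+\int_0^{\sigma(y)}a\ell\,d\tau,\qquad J_0=\bar J+\operatorname{Div}\int_0^{\sigma(y)}\Lambda\ell\,d\tau.$$
In the layer,
$$D\int_0^{\sigma}a\ell\,d\tau=a(y,\sigma)\Big(Dd_\Gamma-\int_0^\sigma D_y\ell\,d\tau\Big)+\int_0^\sigma D_y(a\ell)\,d\tau,$$
and likewise for $\Lambda$. Since $a$ and $\Lambda$ vanish at $\sigma=1$, both integrals are $C^1$ on $X^\circ$. Moreover
$$|u_0-\bar u|+|Du_0-\zeta_\sigma|+|J_0-\mathcal J(\zeta_\sigma,j_\sigma)|\le C\omega_1\sigma^2.$$

Define
$$\mu_0=\frac{q(p_\sigma)-j_\sigma}{g(y,p_\sigma)},\qquad\text{so that}\qquad F_{\mu_0}(y,\zeta_\sigma)=\mathcal J(\zeta_\sigma,j_\sigma).$$
By (14) and Lemma 4, we have $g(y,p_\sigma)\ge\bar\jmath/2$, $\mu_0<1$, and $\sigma/C\le\mu_0\le C\sigma$. Hence (3) holds if $\omega_1$ is small enough.

Apply Proposition 6 with a gauge below $\min(d_\Gamma,\omega_1)$. It gives a solution $u$ of (1) with $|u-\bar u|\le C\omega_1$. As $y$ approaches $\Gamma$, we have $u-\bar u\to0$ and $\mu_0\to0$. Therefore $u\in C^1(X)$, with $u=\bar u$ and $Du=\zeta_\sigma|_{\sigma=0}$ on $\Gamma$. By the table, $\rho=\bar\rho$ on the initial part and $\rho=\rho_-$ on the exit part. This proves Theorem 3 in case (H).

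In case (G), take $\omega_1$ so small that $|u-\bar u|\le1$. Since $\partial_su>0$ and $u=\bar u$ on $\Gamma$, the map $(s,x)\mapsto(u(s,x),x)$ is a $C^1$ diffeomorphism of $X$ onto $\mathcal R$. Section 2.1 then gives the required solution. At $t=u(s,x)$, with $\bar T=t+\bar\varphi$,
$$(\varphi-\bar\varphi)(t,x)=\bar T(\bar u(s,x),x)-\bar T(u(s,x),x).$$
This is at most $\omega(t,x)$ in absolute value if $\omega_1$ is small enough. ∎

## 5. Proof of Theorem 1

### 5.1. The distance to the boundary

We use the following standard facts about a smooth Riemannian metric on $\overline\Omega$; see [16, 17].

- The inward normal geodesic $\gamma_m(r)$ from $m\in\partial\Omega$ realizes the distance to $\partial\Omega$ exactly for $r\le r_*(m)$, where $r_*(m)>0$.
- The cut locus $\{\gamma_m(r_*(m))\}$ is a compact null subset of $\Omega$. Its complement consists of the points that have a unique minimizing geodesic and are not focal along it.
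- The map $(m,r)\mapsto\gamma_m(r)$ is a diffeomorphism from $\{0\le r<r_*(m)\}$ onto this complement. There the distance is smooth, and its Hessian is bounded above in terms of curvature bounds for the metric and the boundary.

For a smooth family of metrics, the complement of the cut locus is open jointly in the point and the parameter. This follows from the second fact, the compactness of minimizing geodesics, and the inverse function theorem. So $r_*$ is jointly lower semicontinuous. It is jointly upper semicontinuous because limits of minimizers minimize.

Off the cut locus, define $h$ by integrating along $\gamma_m$, from the boundary, a smooth function that dominates the reciprocal of the distance to the cut locus. For a family, use the distance to the joint cut locus. Then $h$ is smooth and
$$h=0\text{ on }\partial\Omega,\qquad\partial_rh>0,\qquad h\to\infty\text{ at the cut locus}.\tag{15}$$

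### 5.2. A slow plan

Let $\Sigma$ be the Euclidean cut locus, and let $h$ be as in (15). If there is a diffeomorphism $\Psi$ of $\overline\Omega$ onto the closed unit ball, use instead $\Sigma=\Psi^{-1}(0)$ and $h=-\log|\Psi|$. In both cases $h:\overline\Omega\setminus\Sigma\to[0,\infty)$ is proper and has no critical points.

Put $Y=\nabla h/|\nabla h|^2$. Choose a smooth $a:[0,\infty)\to(0,\infty)$ so small and so rapidly decreasing that
$$-a'(h)\ge a(h)\,|\operatorname{div}Y|,\qquad a(h)\,|Y|<v(\sup\rho_0).$$
Let $\Phi=\int_0^hd\tau/a(\tau)$, which tends to infinity at $\Sigma$. Let $\bar\varphi=K\Phi$.

The field $\bar V=-\nabla\bar\varphi/|\nabla\bar\varphi|^2=-a(h)Y/K$ has nonnegative divergence. Its backward flow exists for all times, since $\bar\varphi$ is proper and increases at unit rate along it. Transporting $\rho_0$ by $\bar V$ therefore gives a continuous $\bar\rho$ on $\mathcal R$ with $0<\bar\rho\le\sup\rho_0$. With $\bar v=|\bar V|$, this is a slow plan.

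Let $(\rho,\varphi)$ be given by Theorem 3 with $\omega=1$, and let $T=t+\varphi$. Since $\partial_tT>0$,
$$T(t,x)\ge T(0,x)=K\Phi(x).\tag{16}$$

### 5.3. Optimality

Let $x\in\Omega\setminus\Sigma$. Along any integral curve of the continuous field $V$ starting at $(t_0,x)$, the function $T$ is constant. By (16) the curve stays away from $\Sigma$. Since $\varphi\ge-1$ decreases at unit rate, the curve reaches $\partial\Omega$, and it does so at time $T(t_0,x)$. In particular $\varphi>0$ in $\Omega\setminus\Sigma$.

Now let $\gamma$ be any admissible path from $(t_0,x)$ that first reaches $\partial\Omega$ at time $t_1<\infty$. While $\gamma$ is outside $\Sigma$,
$$\frac d{dt}T(t,\gamma(t))\ge\partial_tT-v(\rho)|\nabla T|=0.$$
If $\gamma$ met $\Sigma$, then $T\le t_1$ along $\gamma$ after the last meeting. This contradicts (16), because $\Phi\to\infty$ at $\Sigma$. Hence $\gamma$ avoids $\Sigma$, and $t_1\ge T(t_0,x)$.

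So $\varphi$ is the value function, and every integral curve of $V$ is optimal. The values of $\rho$ on $\Sigma$ played no role.

### 5.4. The measure on paths

By continuity up to the boundary, every $\phi\in C^1_c(\mathcal R)$ satisfies
$$\int_0^\infty\!\!\int_\Omega\rho\,(\partial_t\phi+V\cdot\nabla\phi)+\int_\Omega\rho_0\,\phi(0,\cdot)=\int_0^\infty\!\!\int_{\partial\Omega}f(\rho)\,\phi .$$
For $\phi\in C^1_c([0,\infty)\times\overline\Omega)$, apply this identity to $\phi\,\chi(T)$ with $\chi\in C_c^1((0,\infty))$. This product has compact support in $\mathcal R$. Since $\partial_tT+V\cdot\nabla T=0$, no derivative of $\chi$ appears. Letting $\chi\uparrow1$ gives the identity for $\phi$ itself. In particular (C) holds across $\Sigma$.

Set $V=0$ outside $\Omega\setminus\Sigma$. The narrowly continuous family of measures
$$\rho(t)\,dx|_\Omega+\Big(\int_0^tf(\rho(\tau,\cdot))\,d\tau\Big)\mathcal H^{d-1}|_{\partial\Omega}$$
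then solves the continuity equation in $\mathbb R^d$ with the bounded Borel field $V$. By the superposition principle [4, Theorem 8.2.1], applied on consecutive unit intervals, these measures are the marginals of a measure $\mathbf Q$ concentrated on integral curves of $V$.

Almost every such curve stays in $\overline\Omega$ and starts at some $x\in\Omega\setminus\Sigma$. By Section 5.3 it exits optimally, at time $K\Phi(x)$. It cannot re-enter $\Omega$, since $\varphi$ would have to increase from zero. So it then stays at rest, and $\mathbf Q$ is the required equilibrium. ∎

## 6. Proof of Theorem 2

### 6.1. A slow plan

Let $\bar\rho=e^{-\varepsilon t}\rho_0$. Let $\bar\varphi(t,\cdot)$ be the distance to $\partial\Omega$ in the metric $c(\bar\rho(t,\cdot))^2dx^2$, and let $S_t$ be its cut locus. These metrics lie in the compact family $c(\vartheta\rho_0)^2dx^2$, $0\le\vartheta\le1$. By Section 5.1, $S=\bigcup_t\{t\}\times S_t$ is closed and $\bar\varphi$ is smooth off $S$.

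In the coordinates $(m,r)$ write $dx=\mathcal D\,dm\,dr$, and note that $\partial_r=v(\bar\rho)^2\nabla\bar\varphi$. Define
$$\psi=\frac\varepsilon{\mathcal D}\int_r^{r_*}\bar\rho\,\mathcal D\,dr'.$$
This function is positive and continuous on $\mathcal R$. We have $\partial_r(\mathcal D\psi)=-\varepsilon\bar\rho\mathcal D$, and $\mathcal D\psi=0$ at $r=r_*$. Integrating by parts in $r$ gives
$$\partial_t\bar\rho=\operatorname{div}(\psi\,\partial_r)\quad\text{in all of }(0,\infty)\times\Omega.\tag{17}$$

By the Hessian bound, $\partial_r\log\mathcal D=\operatorname{div}(v(\bar\rho)^2\nabla\bar\varphi)$ is bounded above, uniformly in $t$ and $\varepsilon$. So $\psi\le C_1\varepsilon e^{-\varepsilon t}$ for a constant $C_1$, and $\psi<\bar\rho$ when $\varepsilon$ is small. With $\bar v=v(\bar\rho)\psi/\bar\rho$ we obtain a slow plan.

### 6.2. Barriers

For (c) we must prevent descending gradient lines of $\varphi(t,\cdot)$ from running into $S_t$. This needs one addition to the proof of Theorem 3.

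Let $h(t,x)$ be as in (15). The compact sets
$$K_i=\{1/(2i)\le t\le2i,\ \ i\le h\le i+1\}\subset X^\circ,\qquad i\ge1,$$
have disjoint interiors and are locally finite in $X$. Carry out the boundary modification of Section 4 away from them, so that $(u_0,J_0)=(\bar u,\bar J)$ on each $K_i$.

Choose cutoffs $0\le\chi_i\le1$, supported in the interior of $K_i$ and equal to $1$ where $1/i\le t\le i$ and $|h-i-\frac12|\le\frac14$. For small $\kappa_i>0$, choose a smooth $1$-periodic function $W_i$ with
$$-\kappa_i\le W_i'\le W_i'(0)=1-\kappa_i.$$
On $K_i$, with $\lambda_i$ large, put
$$j=\bar\jmath+\chi_i\,(q(\bar p)-\bar\jmath)\,W_i'(\lambda_it+2h),\qquad\mu_0=\frac{q(\bar p)-j}{g(y,\bar p)}.$$
For small $\kappa_i$ we have $j\ge\bar\jmath/2$, so $\mu_0<1$. Also $\mu_0g\ge\kappa_i(q(\bar p)-\bar\jmath)>0$, uniformly in $\lambda_i$.

Let $Y_i$ be a smooth uniform approximation of $\chi_i(q(\bar p)-\bar\jmath)\bar e$, supported in the interior of $K_i$. Add to $J_0$ the field
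$$(-\operatorname{div}G_i,\ \partial_tG_i),\qquad G_i=\lambda_i^{-1}Y_i\,W_i(\lambda_it+2h).$$
It is the divergence of a potential of size $O(1/\lambda_i)$. Choosing first $Y_i$ and then $\lambda_i$ makes $J_0-\mathcal J(\bar\zeta,j)$ arbitrarily small on $K_i$. So (3) still holds, and we conclude as in Section 4.

For each $t\in[1/i,i]$ there is a level of $h(t,\cdot)$ in $[i+\frac14,i+\frac34]$ on which $\lambda_it+2h$ is an integer. On this level $\mu_0\le\kappa_i$, so Proposition 6 gives $|\nabla\varphi-\nabla\bar\varphi|\le C_0\sqrt{\kappa_i}$. The gauge $C_0$ does not depend on $\kappa_i$, and $\nabla\bar\varphi\cdot\nabla h>0$ on $K_i$. Taking each $\kappa_i$ small, we obtain:
$$\text{for every }t>0,\quad\nabla\varphi\cdot\nabla h>0\ \text{ on arbitrarily high level sets of }h(t,\cdot).\tag{18}$$

### 6.3. Conclusion

All the modifications of $\bar u$, and all the potentials, can be made smaller than any gauge on $X$. We may therefore arrange that, in $X^\circ$,
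$$J:=(\rho,\rho V)=\bar J+\operatorname{Div}M,\qquad|\varphi-\bar\varphi|+|M|\le\operatorname{dist}\big(\cdot,\,S\cup(\{0\}\times\partial\Omega)\big)^2 .$$
Extend $(\rho,\varphi)$ by $(\bar\rho,\bar\varphi)$ outside $\mathcal R$. Then $\varphi$ is continuous, and (b) and (d) hold.

*Proof of (a).* Let $\phi\in C_c^\infty((0,\infty)\times\Omega)$. Let $\chi_\tau$ be a cutoff that vanishes near $S$, equals $1$ at distance at least $\tau$ from $S$, and has gradient $O(1/\tau)$. Since $M$ is antisymmetric,
$$\Big|\int(J-\bar J)\cdot\chi_\tau D\phi\Big|=\Big|\int D\phi\cdot M\,D\chi_\tau\Big|=O(\tau).$$
The fields $J$ and $\bar J$ are bounded, and $S$ is null. Letting $\tau\to0$ and using (17) proves (C) in $(0,\infty)\times\Omega$.

Continuity in $L^1$ follows from dominated convergence, because every $S_t$ is null. The outflow $f(\rho)=\bar\rho\bar v$ through $\partial\Omega$ equals that of the plan, so the total masses agree.

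*Proof of (c).* At $t=0$ the solution coincides with the plan, so fix $t>0$. Off $S_t$, equation (H) holds classically. At a point of $S_t$, the difference $\varphi-\bar\varphi$ vanishes to second order, so the two functions have the same sub- and superdifferentials. Also $\rho=\bar\rho$ there. The viscosity inequalities are therefore inherited from $\bar\varphi$.

Let $x\in\Omega\setminus S_t$, and follow an integral curve of the frozen field $V(t,\cdot)$ from $x$. By (18) it stays in a compact subset of $\overline\Omega\setminus S_t$. Along it $\varphi$ decreases at unit rate. Hence it reaches $\partial\Omega$ in time exactly $\varphi(t,x)$.

Conversely, let $\gamma$ be any Lipschitz path from $x$, stopped when it first meets $\partial\Omega$. We show that $\varphi(t,x)\le\int c(\rho)|\dot\gamma|$.

Until $\gamma$ first meets $S_t\cup\partial\Omega$, the decrease of $\varphi$ is bounded by the corresponding part of this integral. At that moment $\varphi=\bar\varphi$, so it remains to bound the decrease of the Lipschitz function $\bar\varphi\circ\gamma$ over the rest of the path. On each later excursion outside $S_t$, its increment equals that of $\varphi\circ\gamma$, which is again bounded by the corresponding part of the integral. At almost all remaining times,
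$$|(\bar\varphi\circ\gamma)'|\le c(\bar\rho)|\dot\gamma|=c(\rho)|\dot\gamma|.$$
Summing these bounds gives the inequality. So $\varphi(t,x)$ is the least travel time. ∎
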